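\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\rt}{\varnothing}

\title{Search trees: Spectral aspects and the continuous part\\ of the limit law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the adjacency eigenvalues of random binary search trees, random recursive trees and conditioned Galton--Watson trees. In each case the empirical eigenvalue distribution is known to converge to a nonrandom limit with many atoms. We show that the limit also has a continuous part, that this part has the same support as the limit itself, and that its mass is the asymptotic proportion of simple eigenvalues.
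\end{abstract}

\section{Introduction}

An algorithm that stores independent random keys one at a time produces a growing random tree. A strong limit theorem for a functional of this tree has two parts: one proves convergence, and one describes the limit. For binary search trees, Gr\"ubel \cite{Gr} obtains both from the convergence of the trees themselves, building on \cite{EGW}. His method covers the path length, the Wiener index and other functionals whose limits are determined near the root. As he points out, it gives no help if the limit is not random.

The spectrum is a basic functional of this second kind. Bhamidi, Evans and Sen \cite{BES} showed that the empirical eigenvalue distribution converges to a nonrandom probability measure $\mu$ for a large class of random trees, and that in the standard models $\mu$ has a dense set of atoms. Much is now known about these atoms. For the uniformly random labelled tree they are exactly the totally real algebraic integers \cite{Sal15}. Salez \cite{Sal20} gives a general formula for their masses, and Dadedzi and Wagner \cite{DW} prove central limit theorems for the multiplicity of a fixed eigenvalue in recursive trees and binary search trees.

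To the best of our knowledge it has remained open, for each of these models, whether the atoms carry all the mass. Bordenave, Sen and Vir\'ag \cite{BSV} obtain a continuous part for infinite random trees that contain an invariant family of two-sided infinite paths, for example for supercritical Galton--Watson trees. The local limits of our trees have one end and hence contain no such path. Indeed, no general theorem for one-ended limits is possible: complete binary trees lead to the canopy tree, whose spectral measure is purely atomic \cite{AW}.

We answer this question for binary search trees, for recursive trees, and for all conditioned critical Galton--Watson trees with finite variance. The last class includes uniform labelled trees and uniform binary trees. First, we show that $\mu$ is never purely atomic, and that its continuous part gives positive mass to every open interval that meets the support of $\mu$. Second, we identify the mass of the continuous part with the limiting proportion of distinct eigenvalues. Third, both results are derived from an estimate for random continued fractions that holds uniformly in the spectral parameter. It shows that two independent trees rarely have an eigenvalue in common that can be seen from both roots.

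The results are stated in Section~2. The estimate is proved in Section~3 and applied in Section~4.

\section{Random trees and their spectra}

We begin with the deterministic relation between the spectrum of a tree and the spectra of its subtrees. We then introduce the random trees and state the main theorem.

\subsection{Some notation}

Trees are finite and rooted. We write $\rt$ for the root, $\#x$ for the number of nodes of $x$, $|u|$ for the depth of a node $u$, and $u\le v$ if $u$ is on the path from $\rt$ to $v$. The subtree of $x$ rooted at $u$ is $x(u)$. The \emph{branches} $x^1,\ldots,x^r$ of $x$ are the subtrees rooted at the children of $\rt$.

Let $A_x$ be the adjacency matrix of $x$, acting on $\bR^x$ with standard basis $(\delta_u)_{u\in x}$. Vectors on a subtree are extended by zero, and $\Pi_W$ is the orthogonal projection onto a subspace $W$. We write $m(x,\lambda)$ for the multiplicity of $\lambda$ as an eigenvalue of $A_x$, and
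\[
\mu_x:=\frac1{\#x}\sum_\lambda m(x,\lambda)\,\delta_\lambda
\]
for the eigenvalue distribution. Finally, $\Lambda_m$ is the finite set of all eigenvalues of trees with at most $m$ nodes.

\subsection{Visible and hidden eigenvalues}

Consider the rational functions
\[
g_x(z):=\langle\delta_\rt,(z-A_x)^{-1}\delta_\rt\rangle,\qquad s_x(z):=\sum_{i=1}^r g_{x^i}(z),
\]
where $g_x:=0$ for the empty tree. The following identities are standard consequences of Cramer's rule:
\begin{equation}\label{eq:rec}
g_x(z)=\frac1{z-s_x(z)},\qquad \det(z-A_x)=\frac1{g_x(z)}\prod_{i=1}^r\det(z-A_{x^i}),
\end{equation}
\begin{equation}\label{eq:prod}
\langle\delta_u,(z-A_x)^{-1}\delta_\rt\rangle=\prod_{v\le u}g_{x(v)}(z).
\end{equation}
The poles of $g_x$ are real and simple, with positive residues. We call them the \emph{visible} eigenvalues of $x$ and denote their set by $V(x)$. Let
\[
Z(x):=\bigcup_{i=1}^rV(x^i),\qquad c(x,\lambda):=\#\{i:\lambda\in V(x^i)\}.
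\]
Then $Z(x)$ is the set of poles of $s_x$ and the set of zeros of $g_x$, and these zeros are simple. On each component of $\bR\setminus Z(x)$ the function $z-s_x(z)$ increases strictly from $-\infty$ to $\infty$. Hence \emph{each such component contains exactly one point of $V(x)$}. We refer to this as interlacing. It gives $\#V(x)=\#Z(x)+1$ and
\begin{equation}\label{eq:inter}
\bigl|\#(V(x)\cap U)-\#(Z(x)\cap U)\bigr|\le1\qquad\text{for every interval }U.
\end{equation}

Let $\cK_x$ be the smallest $A_x$-invariant subspace that contains $\delta_\rt$. It has an orthonormal basis $\psi_{x,\lambda}$, $\lambda\in V(x)$, consisting of the normalized projections of $\delta_\rt$ onto the eigenspaces. In particular, $\psi_{x,\lambda}(\rt)\ne0$. We put $\psi_{x,\lambda}:=0$ if $\lambda\notin V(x)$. The space $\bR\delta_\rt\oplus\bigoplus_i\cK_{x^i}$ is $A_x$-invariant and hence contains $\cK_x$. Let $\cH_x$ be the orthogonal complement of $\cK_x$ in this space.

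The next lemma says that an eigenvalue becomes hidden precisely when it is visible in two sibling subtrees. This mechanism is classical; closely related formulas are used in \cite{Sal20,DW}.

\begin{lemma}\label{lem:det}
\begin{itemize}
\item[(a)] We have $m(x,\lambda)=1_{V(x)}(\lambda)+h(x,\lambda)$, where
\[
h(x,\lambda):=\sum_{u\in x}\bigl(c(x(u),\lambda)-1\bigr)^+.
\]
\item[(b)] We have $\dim\cH_x=\sum_\lambda(c(x,\lambda)-1)^+$ and the orthogonal decomposition $\bR^x=\cK_x\oplus\bigoplus_{u\in x}\cH_{x(u)}$.
\item[(c)] The elements of $\cH_x$ vanish at $\rt$, and for all $w\in x^i$,
\[
\|\Pi_{\cH_x}\delta_w\|^2\le\sum_{k\ne i}\ \sum_{\lambda\in V(x^k)}\psi_{x^i,\lambda}(w)^2.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Comparing orders of vanishing in \eqref{eq:rec} gives
\begin{equation}\label{eq:mult}
m(x,\lambda)=\sum_im(x^i,\lambda)+1_{V(x)}(\lambda)-1_{Z(x)}(\lambda),
\end{equation}
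and (a) follows by induction. The dimension of $\cH_x$ is $1+\sum_i\#V(x^i)-\#V(x)=\sum_i\#V(x^i)-\#Z(x)$, which is the value stated in (b). The decomposition again follows by induction.

The space $\cH_x$ is invariant and orthogonal to $\delta_\rt$, so it is spanned by eigenvectors $f$ with $f(\rt)=0$. If $\lambda$ is the eigenvalue of such an $f$, then the restriction of $f$ to $x^i$ is a multiple of $\psi_{x^i,\lambda}$. The eigenvalue equation at $\rt$ says that the values of $f$ at the children of $\rt$ have sum 0. Hence at least two of these multiples are nonzero. Thus $\cH_x$ lies in the span of the orthonormal vectors $\psi_{x^i,\lambda}$ with $\lambda\in V(x^i)$ and $c(x,\lambda)\ge2$, which implies (c).
\end{proof}

We will also use two elementary facts. The visible eigenvalues of the complete $k$-ary tree of height $j$ are
\begin{equation}\label{eq:kary}
2\sqrt k\,\cos\frac{i\pi}{j+2},\qquad i=1,\ldots,j+1,
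\end{equation}
as one sees by restricting $A_x$ to functions of the depth. Further, if no node of $x$ has more than $k$ children, then all eigenvalues of $x$ lie in $[-2\sqrt k,2\sqrt k]$.

\subsection{Three models and their limit distributions}\label{sec:models}

Let $X_n$ be the \emph{binary search tree} for $n$ independent uniformly distributed keys; see \cite{Gr}. The \emph{random recursive tree} $R_n$ arises by attaching node $j$ to a uniformly chosen earlier node, for $j=2,\ldots,n$. Let $G$ be a Galton--Watson tree whose offspring variable $\xi$ has mean 1 and finite, positive variance. The \emph{conditioned Galton--Watson tree} $G_n$ is $G$ given $\#G=n$, where $n$ runs through the sizes that have positive probability.

We write $T_n$ for any of these trees and $\Delta$ for the supremum of the possible numbers of children. Thus $\Delta=2$ for $X_n$, $\Delta=\infty$ for $R_n$, and $\Delta=\sup\{k:P(\xi=k)>0\}$ for $G_n$. In each case there is a finite random tree $T$ such that
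\begin{equation}\label{eq:fringe}
\frac1n\,\#\{u\in T_n:T_n(u)=t\}\to P(T=t)\qquad\text{for all trees }t.
\end{equation}
The convergence holds in probability \cite{Ald,Jan16}, and almost surely for $X_n$ and $R_n$ \cite{HJ}. For $G_n$ we have $T=G$.

The existence of the limit distribution is known \cite{BES}. We include the short argument for the form that we need.

\begin{proposition}\label{prop:conv}
There is a probability measure $\mu$ on $\bR$ such that
\[
\sup_{a\in\bR}\bigl|\mu_{T_n}((-\infty,a])-\mu((-\infty,a])\bigr|\to0
\]
in the same sense as in \eqref{eq:fringe}. Its atoms are given by
\begin{equation}\label{eq:atom}
\mu(\{\lambda\})=P(\lambda\in V(T))-P(\lambda\in Z(T)).
\end{equation}
\end{proposition}

\begin{proof}
By interlacing,
\[
f_a(x):=\#\bigl(V(x)\cap(-\infty,a]\bigr)-\#\bigl(Z(x)\cap(-\infty,a]\bigr)\in\{0,1\}.
\]
By \eqref{eq:mult}, the number of eigenvalues of $x$ in $(-\infty,a]$ is $\sum_{u\in x}f_a(x(u))$. Scheff\'e's lemma turns \eqref{eq:fringe} into convergence in total variation, so the distribution functions converge uniformly to $a\mapsto Ef_a(T)$. By dominated convergence this is a distribution function with jumps \eqref{eq:atom}.
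\end{proof}

Let $\mu_c:=\mu-\sum_\lambda\mu(\{\lambda\})\delta_\lambda$ be the continuous part of $\mu$, and let $\kappa:=\mu_c(\bR)$. Here is our main result.

\begin{theorem}\label{thm:main}
For binary search trees, random recursive trees and conditioned Galton--Watson trees the following holds.
\begin{itemize}
\item[(a)] Both $\mu$ and $\mu_c$ have support $[-2\sqrt\Delta,2\sqrt\Delta]$, which is to be read as $\bR$ if $\Delta=\infty$. In particular, $\kappa>0$.
\item[(b)] The number of distinct eigenvalues of $T_n$, the number of simple eigenvalues and the number of visible eigenvalues, each divided by $n$, converge in mean to $\kappa$.
\end{itemize}
\end{theorem}

The proof will be given in Section~4, on the basis of the following reduction. Put $H_m(x):=\sum_{\lambda\notin\Lambda_m}h(x,\lambda)$.

\begin{lemma}\label{lem:red}
\begin{itemize}
\item[(a)] For every interval $U$,
\[
\mu_c(U)\ge\limsup_{n\to\infty}\frac1n\,E\#(V(T_n)\cap U).
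\]
\item[(b)] Part (b) of Theorem~\ref{thm:main} holds provided that
\begin{equation}\label{eq:tail}
\lim_{m\to\infty}\limsup_{n\to\infty}\frac1n\,EH_m(T_n)=0.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Let $D(x,U)$ be the number of distinct eigenvalues of $x$ in $U$. For every finite set $F$ we have $D(x,U)\le\#F+\#x\cdot\mu_x(U\setminus F)$. As $\inf_F\mu(U\setminus F)=\mu_c(U)$, Proposition~\ref{prop:conv} gives
\begin{equation}\label{eq:upper}
E\bigl(D(T_n,U)/n-\mu_c(U)\bigr)^+\to0,
\end{equation}
which implies (a).

By Lemma~\ref{lem:det}(a), an eigenvalue with $h(x,\lambda)=0$ is simple and visible, and any other eigenvalue has $m(x,\lambda)\le2h(x,\lambda)$. So at least $\#x\,(1-\mu_x(\Lambda_m))-2H_m(x)$ eigenvalues are both simple and visible. Since $\mu(\Lambda_m)\le1-\kappa$, condition \eqref{eq:tail} shows that each of the three normalized counts has expectation at least $\kappa-o(1)$. Together with \eqref{eq:upper} for $U=\bR$ this proves (b).
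\end{proof}

\section{Arithmetic aspects}

Lemma~\ref{lem:det} directs us to the probability that a given number $\lambda$ is a visible eigenvalue of a random tree. This probability is 0 unless $\lambda$ is algebraic. We therefore fix a real algebraic number $\lambda$ and put
\[
\bK:=\mathbb{Q}(\lambda),\qquad\bP:=\bK\cup\{\infty\},\qquad\tau_a(y):=y+a,\qquad\phi(y):=\frac1{\lambda-y}.
\]
The values $g_x(\lambda)$ and $s_x(\lambda)$ lie in $\bP$, and $g_x(\lambda)=\phi(s_x(\lambda))$. Since residues are positive, the sum defining $s_x(\lambda)$ is $\infty$ as soon as one of its terms is. Along a path towards the root, the value of $g$ is thus subjected to random translations, alternating with $\phi$.

We show that two such steps flatten any distribution on $\bP$. The translations that occur can be extremely small in the usual absolute value, and we need a bound that depends neither on their size nor on $\lambda$. We obtain it by choosing a different absolute value.

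In this section $\|\cdot\|$ is the norm of the real Hilbert space $\ell^2(\bP)$, and measures are identified with their mass functions. A bijection $\chi$ of $\bP$ acts isometrically by $\chi f:=f\circ\chi^{-1}$.

\begin{lemma}\label{lem:pp}
For all $a,b\in\bK\setminus\{0\}$ and all $f\in\ell^2(\bP)$,
\[
\max\bigl\{\|\tau_af-f\|,\ \|\tau_b\phi f-\phi f\|\bigr\}\ge\frac1{125}\,\|f\|.
\]
\end{lemma}

\begin{proof}
If $4ab$ is not an algebraic integer, then $|4ab|>1$ for some non-Archimedean absolute value on $\bK$. In this case let $r:=|2a|$ and $k:=1$. Otherwise the norm of $4ab$ is a nonzero rational integer, so $|4ab|\ge1$ for the absolute value given by some embedding of $\bK$ into $\mathbb{C}$. In this case let $r:=4|a|$ and $k:=8$. Put
\[
D:=\{y\in\bK:|y-\lambda|<r\},\qquad D':=\{y\in\bK:|y|\le1/r\}=\phi(\bP\setminus D).
\]
The sets $D$, $D+ka$, $D+2ka$ are disjoint, and so are $D'$, $D'+kb$, $D'+2kb$. In the first case this follows from the ultrametric inequality, as $|a|\ge|2a|=r$ and $|b|\ge|2b|>1/r$. In the second case it follows from $8|a|=2r$ and $|b|\ge1/r$.

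Let $\|f\|=1$ and let $d$ be the maximum in the statement. We have $\|f1_D\|^2+\|(\phi f)1_{D'}\|^2=1$. Suppose that the first term is at least $1/2$. Then $\|f1_{D+ja}\|\ge2^{-1/2}-16d$ for $0\le j\le16$. On one of three disjoint sets the norm of $f$ is at most $3^{-1/2}$. Hence $16d\ge2^{-1/2}-3^{-1/2}>16/125$. If the second term is at least $1/2$, we argue in the same way with $\phi f$, $D'$ and $b$.
\end{proof}

For a subprobability measure $\sigma$ on $\bK$ define
\[
S_\sigma f(y):=\sum_{a\in\bK}\sigma(a)f(y-a)\quad\text{for }y\in\bK,\qquad S_\sigma f(\infty):=f(\infty).
\]
This operator preserves positivity, commutes with translations and has norm at most 1.

\begin{proposition}\label{prop:gap}
For every $\gamma<1$ there is a $\theta<1$, depending on $\gamma$ only, such that
\[
\|S_{\sigma'}\,\phi\,S_\sigma\|\le\theta\qquad\text{whenever }\|\sigma\|\le\gamma\text{ and }\|\sigma'\|\le\gamma.
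\]
\end{proposition}

\begin{proof}
Let $d(f):=\inf_{a\ne0}\|\tau_af-f\|$. We first show that
\begin{equation}\label{eq:one}
(1-\gamma^2)\,d(f)^2\le4\bigl(\|f\|^2-\|S_\sigma f\|^2\bigr).
\end{equation}
Neither side depends on $f(\infty)$, so let $f(\infty)=0$. If $M\le1$ is the total mass of $\sigma$, then
\begin{align*}
\|f\|^2-\|S_\sigma f\|^2&=(1-M^2)\|f\|^2+\frac12\sum_{a\ne a'}\sigma(a)\sigma(a')\|\tau_af-\tau_{a'}f\|^2\\
&\ge\frac14(1-M^2)\,d(f)^2+\frac12\bigl(M^2-\|\sigma\|^2\bigr)d(f)^2,
\end{align*}
and \eqref{eq:one} follows.

Now let $\|f\|=1$, $f':=S_\sigma f$ and $t:=\|S_{\sigma'}\phi f'\|$, so that $t\le\|f'\|\le1$. We have $d(f')\le d(f)$. Applying \eqref{eq:one} to $(f,\sigma)$ and to $(\phi f',\sigma')$ gives
\[
(1-\gamma^2)\max\{d(f'),d(\phi f')\}^2\le4(1-t^2).
\]
By Lemma~\ref{lem:pp} the maximum is at least $t/125$. Hence $t^{-2}\ge1+(1-\gamma^2)/250^2$.
\end{proof}

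The passage from disjoint translates to a bound on the norm of an averaging operator goes back to Kesten \cite{Kes}. Choosing an absolute value for which two linear maps play ping-pong is the method of Tits \cite{Tits}, and Breuillard \cite{Bre} has shown in great generality that it leads to uniform constants. Lemma~\ref{lem:pp} is an elementary instance for two parabolic maps.

\section{The continuous part}

We now prove Theorem~\ref{thm:main}. For binary search trees and recursive trees we show that a fixed number is rarely visible in a large tree, and then count visible eigenvalues recursively. In a conditioned Galton--Watson tree, small subtrees occur close to the root, and a fixed number may stay visible with positive probability. There we show instead that hidden eigenvectors have little weight far below the node at which they become hidden.

In view of Lemma~\ref{lem:red} and the bound on the eigenvalues noted after \eqref{eq:kary}, two things have to be proved in each case. These are \eqref{eq:tail} and
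\begin{equation}\label{eq:goal}
\limsup_{n\to\infty}\frac1n\,E\#(V(T_n)\cap U)>0\quad\text{for all open intervals }U\subset(-2\sqrt\Delta,2\sqrt\Delta).
\end{equation}
Intervals are understood to be nonempty, and $C$ denotes finite constants that may change from line to line.

\subsection{Binary search trees and recursive trees}

In this subsection $T_n$ is either $X_{n-1}$ or $R_n$; the shift of the index does not affect \eqref{eq:tail} or \eqref{eq:goal}. For $n\ge2$ we split $T_n$ into two parts $T'$ and $T''$. For the search tree these are the left and the right subtree of the root. For the recursive tree we remove the edge between nodes 1 and 2 and let $T'$ be the part that contains the root.

In both cases there is an $I$, uniformly distributed on $\{1,\ldots,n-1\}$, such that, given $I$ and with $J:=n-I$, the two parts are independent and distributed as $T_I$ and $T_J$. Note that
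\begin{equation}\label{eq:mom}
EI^{-s}=EJ^{-s}\le c_s\,n^{-s},\qquad c_s:=\frac{2^s}{1-s},\qquad0<s<1.
\end{equation}

\begin{theorem}\label{thm:rare}
There are $\varepsilon\in(0,1/4]$, $B<\infty$ and $n_1<\infty$ such that
\[
P(\lambda\in V(T_n))\le Bn^{-\varepsilon}\qquad\text{for all }n\ge1\text{ and all }\lambda\in\bR\setminus\Lambda_{n_1}.
\]
\end{theorem}

\begin{proof}
We may assume that $\lambda$ is algebraic. For the search tree let $\nu_n$ be the distribution of $g_{T_n}(\lambda)$. For the recursive tree let $\nu_n$ be the restriction to $\bK$ of the distribution of $s_{T_n}(\lambda)$. In both cases let $\sigma_n$ be the restriction of $\nu_n$ to $\bK$, and put
\[
N_n:=\|\nu_n\|,\qquad p_n:=P(\lambda\in V(T_n)),\qquad z_n:=P(\lambda\in Z(T_n)).
\]
Then $p_n$ equals $\nu_n(\infty)$ or $\nu_n(\lambda)$, respectively, so that $p_n\le N_n$. We will prove that $N_n\le Bn^{-\varepsilon}$.

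\emph{The recursions.} For the search tree we have $g_{T_n}=\phi(g_{T'}+g_{T''})$ at $\lambda$, and for the recursive tree $s_{T_n}=s_{T'}+\phi(s_{T''})$. Hence the conditional version of $\nu_n$ given $I$ is bounded pointwise by
\begin{equation}\label{eq:nu}
\phi S_{\sigma_I}\nu_J+p_I\delta_0\qquad\text{or}\qquad S_{\sigma_I}\phi\nu_J+z_J\nu_I,
\end{equation}
respectively. The second terms account for the events $g_{T'}(\lambda)=\infty$ and $s_{T''}(\lambda)=\infty$. For the search tree, the Cauchy--Schwarz inequality further gives
\begin{equation}\label{eq:p}
p_n=P\bigl(g_{T'}(\lambda)+g_{T''}(\lambda)=\lambda\bigr)\le E[N_IN_J].
\end{equation}
For the recursive tree we have $z_1=0$ and $z_n\le E[z_I+p_J]$, which by induction gives
\begin{equation}\label{eq:z}
z_n\le\sum_{k<n}\frac{p_k}{k}.
\end{equation}

\emph{Small trees.} Let $n_1\ge6$ and $\lambda\notin\Lambda_{n_1}$. For $n\le n_1$ no infinite values occur. Convolution with a probability measure does not increase the norm, so $N_n\le E\min\{N_I,N_J\}$ in this range. For the two rooted trees with three nodes, $s_x(\lambda)$ equals $2/\lambda$ and $1/(\lambda-1/\lambda)$. These values differ because $\pm\sqrt2\in\Lambda_{n_1}$. This gives $N_4=\sqrt5/3$ for the search tree, and $N_3=1/\sqrt2$ for the recursive tree. In both cases $N_4\le0.9$, and hence $N_5\le0.95$ and $N_6\le0.96$. For $n\ge7$ one of $I$ and $J$ is at least 4. Therefore
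\begin{equation}\label{eq:base}
N_n\le\gamma:=0.96\qquad\text{for }4\le n\le n_1.
\end{equation}

\emph{The constants.} Let $\theta$ be associated with $\gamma$ as in Proposition~\ref{prop:gap}. If $J\ge2$, split $T''$ in turn, with $J=I'+J'$. The event $\cE:=\{I\ge4,\ J\ge2,\ I'\ge4\}$ has $P(\cE^c)=O((\log n)/n)$. Since $c_\varepsilon\to1$ as $\varepsilon\to0$, we can choose $\varepsilon\le1/4$ and then $\eta\in(0,\gamma)$ such that
\[
\theta_1:=(\theta+2\eta)\,c_\varepsilon^2<1.
\]
Next we choose $B\ge1$ with $P(\cE^c)\le(1-\theta_1)Bn^{-\varepsilon}$ for all $n\ge2$, and finally $n_1\ge6$ with $Bn_1^{-\varepsilon}\le\varepsilon\eta$. None of these choices depends on $\lambda$.

\emph{The induction.} We have $N_1\le B$. Let $n\ge2$ and suppose that $N_k\le Bk^{-\varepsilon}$ for all $k<n$. Together with \eqref{eq:base} this gives $\|\sigma_k\|\le\gamma$ for $4\le k<n$. Recall that $p_k=0$ for $k\le n_1$. For the search tree and $n_1<k<n$, we obtain from \eqref{eq:p} and \eqref{eq:mom} that
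\[
p_k\le B^2c_{2\varepsilon}k^{-2\varepsilon}\le3B^2k^{-2\varepsilon}\le\eta Bk^{-\varepsilon}.
\]
For the recursive tree and $k<n$, \eqref{eq:z} gives $z_k\le Bn_1^{-\varepsilon}/\varepsilon\le\eta$. In both cases the second term in \eqref{eq:nu} thus has norm at most $\eta BI^{-\varepsilon}$.

In the first term we write $\nu_J$ as the average over $I'$ of its conditional versions. On $\cE^c$ we use the trivial bound 1 for the norm. On $\cE$ we apply \eqref{eq:nu} once more. This produces the operator $S_{\sigma_I}\phi S_{\sigma_{I'}}$, whose norm is at most $\theta$, and an error of norm at most $\eta B(I')^{-\varepsilon}$. Hence, by \eqref{eq:mom},
\begin{align*}
N_n&\le P(\cE^c)+B\,E\bigl[1_{\cE}\bigl(\theta(J')^{-\varepsilon}+\eta(I')^{-\varepsilon}\bigr)\bigr]+\eta B\,EI^{-\varepsilon}\\
&\le(1-\theta_1)Bn^{-\varepsilon}+\theta_1Bn^{-\varepsilon}.
\end{align*}
This completes the induction.
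\end{proof}

Some exceptional set is necessary. For the search tree and $\lambda=0$ we have $p_n=E[(1-p_I)(1-p_J)]$, so that $p_n$ does not tend to 0.

\begin{proof}[Proof of Theorem~\ref{thm:main} for $X_n$ and $R_n$]
Let $Y:=V(T')$ for the search tree and $Y:=Z(T')$ for the recursive tree. In both cases
\begin{equation}\label{eq:split}
Z(T_n)=Y\cup V(T''),\qquad h(T_n,\lambda)=h(T',\lambda)+h(T'',\lambda)+1_{Y\cap V(T'')}(\lambda),
\end{equation}
and $Y$ is independent of $T''$ given $I$.

We first verify \eqref{eq:tail}. Let $m\ge n_1$ and $t_n:=E\#\bigl((Y\cap V(T''))\setminus\Lambda_m\bigr)$. Then $t_n=0$ for $n\le m$. Theorem~\ref{thm:rare} and \eqref{eq:mom} give $t_n\le c_\varepsilon Bn^{1-\varepsilon}$. By \eqref{eq:split} the sequence $EH_m(T_n)$ satisfies the Quicksort recursion with toll $t_n$, and its solution is
\[
EH_m(T_n)=t_n+2n\sum_{k<n}\frac{t_k}{k(k+1)}\le Cn^{1-\varepsilon}+Cnm^{-\varepsilon}.
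\]
This proves \eqref{eq:tail}.

For \eqref{eq:goal} we may shrink $U$ so that $U\cap\Lambda_{n_1}=\emptyset$. Put
\[
a_n:=E\#(V(T_n)\cap U),\qquad\bar a_n:=\frac1n\sum_{k=1}^na_k,\qquad\ell_n:=E\#(Y\cap V(T'')\cap U).
\]
Given $I$, the expected size of $Y\cap V(T'')\cap U$ is at most $J$. By Theorem~\ref{thm:rare} and \eqref{eq:inter} it is also at most $BJ^{-\varepsilon}(a_I+1)$. Using the first bound for $J\le n^{1/3}$ and the second otherwise, we get
\begin{equation}\label{eq:loss}
\ell_n\le Cn^{-\varepsilon/3}(1+\bar a_{n-1}).
\end{equation}
From \eqref{eq:split} and \eqref{eq:inter} it follows that, for all large $n$,
\[
a_n\ge2\bar a_{n-1}-2-\ell_n\ge(2-Cn^{-\varepsilon/3})\,\bar a_{n-1}-3.
\]
In terms of $y_n:=\bar a_n/(n+1)$ this reads
\[
y_n\ge\Bigl(1-\frac{Cn^{-\varepsilon/3}}{n+1}\Bigr)y_{n-1}-\frac3{n(n+1)}.
\]
The product of the factors in parentheses converges. Hence, for all sufficiently large $m$,
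\[
\inf_{n>m}y_n\ge\frac{y_m}2-\frac3{m+1}=\frac{\bar a_m-6}{2(m+1)}.
\]
If the sequence $(\bar a_m)$ is unbounded, then $\liminf_n\bar a_n/n>0$, and \eqref{eq:goal} follows. It remains to prove unboundedness.

With probability 1, every node of the complete infinite binary tree eventually belongs to the search tree; see \cite[Section 2.3]{Gr}. The spectral measure of $X_n$ at the root is concentrated on $V(X_n)$, and its moments count closed walks from the root. It therefore converges weakly to the spectral measure at the root of the infinite binary tree, which is the semicircle law on $[-2\sqrt2,2\sqrt2]$. So every open subinterval of $U$ eventually meets $V(X_n)$, and $a_n\to\infty$ by Fatou's lemma.

For the recursive tree, use \eqref{eq:kary} to choose a tree $t$ with two visible eigenvalues in $U$. Let $r_n$ be the probability that $R_n$ has a branch isomorphic to $t$. Then $a_n\ge r_n$ by interlacing. Every branch of $T'$ is a branch of $R_n$, so $r_n\ge Er_I$, and the arithmetic means of $(r_n)$ are nondecreasing. As $r_{\#t+1}>0$, there is a $c>0$ with $\bar a_n\ge c$ for all large $n$.

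Suppose that $(\bar a_n)$ is bounded. Then $\ell_n\to0$ by \eqref{eq:loss}. Let $b_n:=E\#(Z(R_n)\cap U)$, with arithmetic means $\bar b_n$. By \eqref{eq:split},
\[
b_n=\bar b_{n-1}+\bar a_{n-1}-\ell_n\ge\bar b_{n-1}+c/2
\]
for all large $n$. Thus $\bar b_n-\bar b_{n-1}\ge c/(2n)$, and $\bar b_n\to\infty$. This contradicts $\bar b_n\le\bar a_n+1$.
\end{proof}

\subsection{Conditioned Galton--Watson trees}

Suppose that a set $M(y)\subset y$ of \emph{marked} nodes has been specified for every tree $y$. For $j\ge1$ let
\[
L_j(x):=\sum_{u\in x,\,|u|=j}\ \sum_{w\in M(x(u))}\|\Pi_{\cH_x}\delta_w\|^2.
\]
This is the weight that $\cH_x$ puts on the marked nodes of the subtrees rooted at depth $j$. The following estimate is for the unconditioned tree $G$.

\begin{theorem}\label{thm:depth}
There are $C<\infty$ and $\rho<1$, depending only on the distribution of $\xi$, such that
\[
EL_j(G)\le C\sqrt{\alpha\beta}\,\rho^{\,j}\qquad\text{for all }j\ge1,
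\]
where $\alpha:=P(M(G)\ne\emptyset)$ and $\beta:=E\#M(G)$.
\end{theorem}

\begin{proof}
Put $p(\lambda):=P(\lambda\in V(G))$ and, for $j\ge0$,
\[
q_j(\lambda):=E\sum_{|u|=j}\ \sum_{w\in M(G(u))}\psi_{G,\lambda}(w)^2.
\]
Both vanish unless $\lambda$ is algebraic. Lemma~\ref{lem:det}(c) and the independence of the branches give
\begin{equation}\label{eq:pq}
EL_{j+1}(G)\le E[\xi(\xi-1)]\sum_\lambda p(\lambda)q_j(\lambda).
\end{equation}
As $E\xi=1$, we have $Ec(G,\lambda)=p(\lambda)$. So \eqref{eq:atom} becomes
\[
\mu(\{\lambda\})=E(c(G,\lambda)-1)^+\ge P(\xi\ge2)\,p(\lambda)^2.
\]
The atoms of $\mu$ have total mass at most 1, and hence $\sum_\lambda p(\lambda)^2\le1/P(\xi\ge2)$. Further, $\sum_\lambda q_j(\lambda)\le\beta$, because $\sum_\lambda\psi_{x,\lambda}(w)^2\le1$ and the expected number of nodes at depth $j$ is 1. We will show that, for some $\theta<1$,
\begin{equation}\label{eq:q}
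\sup_\lambda q_j(\lambda)\le\alpha\,\theta^{\lfloor j/2\rfloor}.
\end{equation}
The theorem then follows on applying the Cauchy--Schwarz inequality to \eqref{eq:pq}.

Fix an algebraic $\lambda$. Call a node $u$ of $x$ \emph{open} if the following holds for every $v$ with $\rt\ne v\le u$: if $g_{x(v')}(\lambda)=\infty$ for some sibling $v'$ of $v$, then also $g_{x(v)}(\lambda)=\infty$. Ancestors of open nodes are open.

We claim that $\psi_{x,\lambda}(w)\ne0$ implies that $w$ is open. Indeed, the left-hand side of \eqref{eq:prod}, taken at the node $w$, has residue $\psi_{x,\lambda}(\rt)\psi_{x,\lambda}(w)\ne0$ at $\lambda$. On the right-hand side all zeros and poles of the factors are simple. A pole of the factor for a node $v\ne\rt$ is cancelled by a zero of the factor for its parent. So the product can only have a pole if there are no further zeros. A sibling $v'$ of $v$ with $g_{x(v')}(\lambda)=\infty$ forces a zero at the parent, and this zero must then be matched by a pole at $v$. This proves the claim.

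For $y\in\bP$ let
\[
f_j(y):=E\Bigl[1_{\{g_G(\lambda)=y\}}\,\#\{u\in G:|u|=j,\ u\text{ open},\ M(G(u))\ne\emptyset\}\Bigr].
\]
As $\psi_{G,\lambda}$ has norm at most 1, the claim gives $q_j(\lambda)\le f_j(\infty)$. Also, $\|f_0\|\le\alpha$.

Let $\hat\xi$ have the size-biased distribution $P(\hat\xi=k)=kP(\xi=k)$. Let $\sigma$ be the restriction to $\bK$ of the distribution of the sum of $\hat\xi-1$ independent copies of $g_G(\lambda)$. We decompose according to the branch that contains $u$. If the value of $g$ for this branch is finite, then openness requires the sum over the other branches to be finite. If it is $\infty$, there is no such requirement. This gives
\[
f_{j+1}=\phi S_\sigma f_j.
\]

It remains to bound $\|\sigma\|$ away from 1, uniformly in $\lambda$. Fix $k\ge2$ with $P(\xi=k)>0$, and note that $P(\xi=0)>0$. Consider two outcomes with $\hat\xi=k$. In the first, all $k-1$ trees are single nodes. In the second, one of them consists of a root with $k$ leaves and the others are single nodes. Both outcomes have probability at least some $\eta>0$. If $\lambda=0$ or $\lambda^2=k$, then one of the two sums is infinite. Otherwise they differ by
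\[
\frac{\lambda}{\lambda^2-k}-\frac1\lambda=\frac{k}{\lambda(\lambda^2-k)}\ne0.
\]
In either case $\|\sigma\|^2\le\max_a\sigma(a)\le1-\eta$. Proposition~\ref{prop:gap} now gives $\|f_{j+2}\|\le\theta\|f_j\|$, with $\theta<1$ independent of $\lambda$. This proves \eqref{eq:q}.
\end{proof}

To pass to the conditioned trees we use three known estimates. The first two are
\begin{equation}\label{eq:gw1}
C^{-1}k^{-3/2}\le P(\#G=k)\le Ck^{-3/2},\qquad E\#\{u\in G_k:|u|=j\}\le Cj,
\end{equation}
valid for all possible sizes $k$ and all $j\ge1$; see \cite{Jan16} and \cite[Theorem 1.13]{Jan06}. The third is
\begin{equation}\label{eq:gw2}
E\#\{u\in G_n:G_n(u)=t\}\le C\,n^{3/2}(n-\#t+1)^{-1/2}\,P(G=t)
\end{equation}
for all trees $t$ with $\#t\le n$. It follows from the exact formula in \cite[Lemma 5.1]{Jan16} and the local limit theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main} for $G_n$]
First let $M(y)$ consist of the root of $y$. Then $\alpha=\beta=1$ and $\dim\cH_x=\sum_{j\ge1}L_j(x)$. Moreover, $L_j(x)$ is at most the number of nodes at depth $j$. By \eqref{eq:gw1} and Theorem~\ref{thm:depth}, for every $j_0\ge1$,
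\[
E\dim\cH_{G_k}\le Cj_0^2+Ck^{3/2}\sum_{j>j_0}\rho^{\,j}.
\]
Taking for $j_0$ a suitable multiple of $\log k$ gives $E\dim\cH_{G_k}\le C\log^2k$ for $k\ge2$. With \eqref{eq:gw1} and \eqref{eq:gw2} we obtain
\begin{equation}\label{eq:big}
E\sum_{u:\,\#G_n(u)>m}\dim\cH_{G_n(u)}\le Cn\sum_{k>m}k^{-3/2}\log^2k+Cn^{1/2}\log^2n.
\end{equation}
Subtrees with at most $m$ nodes do not contribute to $H_m$. By Lemma~\ref{lem:det}(b), the left-hand side of \eqref{eq:big} is therefore an upper bound for $EH_m(G_n)$. This proves \eqref{eq:tail}.

We turn to \eqref{eq:goal}. After shrinking $U$ we may assume that
\[
U=(z_0-2r,z_0+2r)\subset(-2\sqrt k,2\sqrt k)
\]
for some $k\ge2$ with $P(\xi=k)>0$. By \eqref{eq:kary} there is a complete $k$-ary tree $y$ with two visible eigenvalues $\lambda_1<\lambda_2$ in $(z_0-r,z_0+r)$. Let $t_0$ be a single node, and let $t_l$ be the tree whose branches are $t_{l-1}$ and $k-1$ copies of $y$. The set $Z(t_l)$ contains $V(t_{l-1})$, $\lambda_1$ and $\lambda_2$. Interlacing and induction thus give
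\[
\#\bigl(V(t_l)\cap(\lambda_1,\lambda_2)\bigr)\ge l,\qquad\text{while }\#t_l\le Cl.
\]

Fix $l\ge2$ and put $t:=t_l$ and $\alpha:=P(G=t)>0$. Let $W_t$ consist of those vectors in the span of $\psi_{t,\lambda}$, $\lambda_1<\lambda<\lambda_2$, that vanish at the root of $t$. Then $W_t\subset\cK_t$ and $\dim W_t\ge l-1$.

Now let $x$ be any tree, and let $N(x)$ be the number of nodes $u$ with $x(u)=t$. These copies of $t$ are disjoint. Let $W\subset\bR^x$ be the orthogonal sum of the corresponding copies of $W_t$. Since the vectors in $W_t$ vanish at the root of $t$, the matrix $A_x$ acts on each copy of $W_t$ as $A_t$ does. Hence $\|(A_x-z_0)f\|\le r\|f\|$ for all $f\in W$.

Let $Q$ be the spectral projection of $A_x$ for the interval $U$. It follows that $\|f-Qf\|^2\le\|f\|^2/4$ for $f\in W$. The projections $Q$ and $\Pi_{\cK_x}$ commute, and their product has rank $\#(V(x)\cap U)$. Summing over an orthonormal basis $(f_i)$ of $W$ and using Lemma~\ref{lem:det}(b), we get
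\begin{align}
\#(V(x)\cap U)&\ge\sum_i\|Q\Pi_{\cK_x}f_i\|^2\notag\\
&\ge\frac34\,(l-1)N(x)-\sum_{v\in x}\sum_i\|\Pi_{\cH_{x(v)}}f_i\|^2.\label{eq:trace}
\end{align}

Take now as the marked nodes all nodes of a tree if this tree equals $t$, and no nodes otherwise. Then $\beta=\alpha\,\#t$. Put $L:=\sum_{j\ge1}L_j$. A copy of $W_t$ is orthogonal to $\cH_{x(v)}$ unless $v$ is a proper ancestor of the root of that copy. For $v$ inside the copy this follows from $W_t\subset\cK_t$ and Lemma~\ref{lem:det}(b); for the remaining $v$ the supports are disjoint. Hence the inner sum in \eqref{eq:trace} is at most $L(x(v))$.

As the copies of $t$ are disjoint, we have $L(x)\le\dim\cH_x$. We use \eqref{eq:fringe} for subtrees with at most $m$ nodes and \eqref{eq:big} for the others, and then let $m\to\infty$. With Theorem~\ref{thm:depth} this gives
\[
\limsup_{n\to\infty}\frac1n\,E\sum_{v\in G_n}L(G_n(v))\le EL(G)\le C\alpha\sqrt{\#t}\le C\alpha\sqrt l,
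\]
where $C$ does not depend on $l$. Since $EN(G_n)/n\to\alpha$, we conclude from \eqref{eq:trace} that
\[
\liminf_{n\to\infty}\frac1n\,E\#(V(G_n)\cap U)\ge\alpha\Bigl(\frac34(l-1)-C\sqrt l\Bigr).
\]
The right-hand side is positive if $l$ is large. This proves \eqref{eq:goal}.
\end{proof}

\subsection{Other spectral questions and tree structures}

The randomness of the subtrees enters through the condition $\|\sigma\|\le\gamma<1$ in Proposition~\ref{prop:gap}, and it is essential. In a complete binary tree any two siblings have the same subtree, so every eigenvalue that is visible in one of them is also visible in the other. By \eqref{eq:kary} and Lemma~\ref{lem:det}, such a tree with $n$ nodes has only $O(\log^2n)$ distinct eigenvalues. The binary search tree looks like a complete binary tree near its root, but by Theorem~\ref{thm:main} it has about $\kappa n$ distinct eigenvalues.

The constant $\kappa$ has a combinatorial description. For Galton--Watson trees, the formula for $\mu(\{\lambda\})$ in the proof of Theorem~\ref{thm:depth} and Lemma~\ref{lem:det}(b) give
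\[
\kappa=1-E\dim\cH_G.
\]
Restricting the expectation to small trees gives upper bounds for $\kappa$, and it shows that $\kappa<1$. The lower bounds that our proofs provide are far too small to be of numerical interest.

Several questions remain open. We have not determined whether $\mu_c$ is absolutely continuous, singular or of mixed type. This would require estimates for the probability that $g_x(\lambda)$ falls into a short interval, whereas Proposition~\ref{prop:gap} only controls single points. We also do not know whether the convergence in Theorem~\ref{thm:main}(b) holds almost surely along the search tree chain; the difficulty is that a single insertion may change the number of distinct eigenvalues considerably. Finally, Lemma~\ref{lem:det} and Proposition~\ref{prop:gap} do not depend on the tree model. We expect them to apply also to preferential attachment trees and to general split trees, which we have not treated here.

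\end{document}
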